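# Solving random real polynomial systems in logarithmically many rounds: Prox-linear descent and a nearly matching lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of finding a real zero of $d-1$ random homogeneous polynomials of bounded degree in $d$ variables, using evaluations of the system and its Jacobian. We give an algorithm that succeeds with high probability after $O(\log d)$ rounds of evaluations. It makes $(\log d)^{O(\log\log d)}$ evaluations in total and runs in time $N^{1+o(1)}$, where $N$ is the number of coefficients. We also prove that any algorithm making at most $d^{1-\delta}$ evaluations needs $\Omega(\log d/\log\log d)$ rounds. This determines the adaptive complexity of the real form of Smale's 17th problem, in bounded degree, up to a factor $\log\log d$. The main tool is a one-step prediction for a prox-linear update whose fluctuations shrink with the residual.

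## 1 Introduction

We consider $n=d-1$ independent random polynomials $F=(F_1,\dots,F_n)$ on $\mathbb R^d$, drawn from the Kostlan model
$$F_i(x)=\sum_{k_1+\dots+k_d=p_i}\Big(\frac{p_i!}{k_1!\cdots k_d!}\Big)^{1/2}\omega_{i,k}\,x^k,\qquad \omega_{i,k}\overset{\rm iid}{\sim}\mathsf N(0,1).\tag{1}$$
Equivalently, $\mathbb E F_i(x)F_i(x')=\langle x,x'\rangle^{p_i}$. The degrees satisfy $2\le p_i\le P$ for a fixed $P$, and $N\ge d^3/3$ denotes the number of coefficients. The task is to find an *approximate zero*: a unit vector from which Newton's method converges quadratically to a zero of $F$. Smale (1998) posed the complex version as his 17th problem and singled out the real version as harder.

An *evaluation* at $x$ returns $F(x)$ and $DF(x)$. A *round* is a batch of evaluations whose points may depend on earlier rounds.

Our algorithm is built on a damped prox-linear step. Let $J$ be a Jacobian, and split the residual as $r+g$, where $r$ is what the previous linearization predicted. Given $\lambda,\tau>0$, put
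$$R=\lambda(JJ^\top+\lambda I)^{-1},\qquad \theta=\min\Big\{1,\frac{\lambda\tau}{16\,r^\top(I-R)r}\Big\}.$$
The step is
$$w=\arg\min_{w'}\big\{|\theta r+g+Jw'|^2+\lambda|w'|^2\big\}=-J^\top(JJ^\top+\lambda I)^{-1}(\theta r+g).\tag{2}$$

### 1.1 Motivation and main contributions

**Motivation #1: The cost of one zero.** Reading the input takes time $N$. Over $\mathbb C$, Lairez (2020) reached time $N^{1+o(1)}$ when both the dimension and the degree grow. Over $\mathbb R$ and in bounded degree, the best published algorithm takes time $O(Nd^{9/2})$ and must discard order $\sqrt{d\log d}$ equations (Montanari and Subag, 2024). Can the full real system be solved in essentially the time needed to read it?

**Motivation #2: How sequential is the problem?** The known guarantees for continuation methods and for Hessian descent involve polynomially many steps, each depending on the last. How many rounds does the problem itself require?

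**Main contributions.** We answer both questions in bounded degree.

1. **A one-step prediction that scales with the residual.** The step (2) contracts the predicted residual at a rate set by a resolvent trace, with deviations proportional to the current scale (Theorem 1).
2. **Almost linear time and logarithmically many rounds.** Iterating this prediction solves the square real system in $O(\log d)$ rounds and time $N^{1+o(1)}$ (Theorem 2).
3. **A nearly matching lower bound.** No algorithm with $d^{1-\delta}$ evaluations can save more than a factor $O(\log\log d)$ in the number of rounds (Theorem 3).

### 1.2 Related work

**Smale's 17th problem.** The complex problem was solved by Beltrán and Pardo (2009), Bürgisser and Cucker (2011) and Lairez (2017). Bürgisser, Cucker and Lairez (2023) treat black-box evaluation with polynomially many calls. These methods use the fact that complex zeros persist along generic paths of systems, which fails over $\mathbb R$.

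The closest work is Montanari and Subag (2024). In bounded degree, their Hessian descent solves $d-O(\sqrt{d\log d})$ real equations in $O(d^{3/2})$ steps. They handle $d-1$ equations when the maximal degree is at least $d^2$. The survey of Subag (2026) reports the same range. Montanari and Subag (2026) prove hardness for Lipschitz algorithms when $n/d$ exceeds a threshold. We know of no earlier lower bound on rounds for arbitrary algorithms in model (1). Theorem 3 is closest in spirit to the query lower bounds for eigenvectors of Simchowitz, El Alaoui and Recht (2018).

**One-step predictions.** Our starting point is Lou, Verchand and Pananjady (2024), who study a stochastic prox-linear method for matrix sensing. They predict one step through leave-one-out identities and resolvent traces, following El Karoui et al. (2013). Their fluctuation bounds scale with the current error, so the prediction stays useful as that error vanishes. We transfer this idea to a problem with no fresh samples. Fresh randomness comes instead from orthogonal increments, a device of Subag (2021) related to the Gaussian conditioning of Bolthausen (2014).

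### 1.3 Notation and organization

We write $|\cdot|$ for Euclidean and operator norms, $|\cdot|_F$ for the Frobenius norm, and $\Pi_Y$ for the projection onto $Y$. Singular values are listed in increasing order. Define
$$\mathsf N_\lambda(J)=\lambda\operatorname{tr}(J^\top J+\lambda I)^{-1}.$$
Deleting a row or column changes $\mathsf N_\lambda(J)$ and $\mathsf N_\lambda(J^\top)$ by at most one. A square matrix of size comparable to $n$ is *regular from $j_0$* if $\sigma_j\asymp j/\sqrt n$ for all $j\ge j_0$.

Constants $c,C$ depend only on $P$. The letter $L$ denotes a power of $\log d$, with exponent depending only on $P$, that may change between lines. "With high probability" (whp) means with probability tending to one as $d\to\infty$.

Section 2 states the results and Section 3 describes the algorithm. Sections 4–6 prove the theorems. The appendices contain deferred proofs and the cited Gaussian facts (G1)–(G4).

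## 2 Main results

### 2.1 A one-step prediction

**Theorem 1.** *Fix $A\ge1$. There are $\Theta,\gamma_*,c_*>0$, depending only on $A$ and $P$, with the following property. Let $r$ and $B$ be fixed. Let $J=B+\Xi$, where $\Xi$ has independent rows $\mathsf N(0,s_i^2I)$ with $s_i^2\ge\tau/P$. Let $g$ be an independent centered Gaussian vector with covariance at most $\tau^2I$. Suppose that $\kappa>0$ and*
$$\gamma:=\tau\kappa/\lambda\le\gamma_*,\qquad |r|^2\le\Theta\lambda\tau .$$
*On the event $\{\mathsf N_\lambda(J)\ge\kappa/A,\ \mathsf N_\lambda(J^\top)\le A\kappa\}$, except with probability $3e^{-c_*\gamma\kappa}$, the step (2) satisfies*
$$|w|^2\le\tau/4,\qquad |r+g+Jw|^2\le(1-c_*\gamma)\,\Theta\lambda\tau .$$

There is no additive error term. The failure probability depends on $\kappa$ and $\gamma$, and not on the dimension. We will use the theorem with $\kappa$ as small as $\log\log d$.

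### 2.2 Convergence result

**Theorem 2.** *There is a randomized algorithm that makes $(\log d)^{C\log\log d}$ evaluations in at most $C\log d$ rounds and, with high probability, returns a unit vector $\hat x$ with*
$$|F(\hat x)|\le 2^{-d/2},\qquad \sigma_1\big(DF(\hat x)|_{\hat x^\perp}\big)\ge 1/d.\tag{3}$$
*Given the coefficients of $F$, it uses $N(\log d)^{C\log\log d}=N^{1+o(1)}$ operations.*

Three remarks follow. First, we count real arithmetic operations and Gaussian samples, and charge $O(d^3)$ for a singular value decomposition. Second, the derivatives of $F$ on the ball of radius two are whp at most $C\sqrt N$. Hence (3) certifies an approximate zero, by the Newton–Kantorovich theorem. Third, systems with fewer equations can be padded with random quadrics.

### 2.3 A lower bound on the number of rounds

**Theorem 3.** *Fix $\delta\in(0,1)$. Suppose a randomized algorithm makes at most $d^{1-\delta}$ evaluations in at most $\frac\delta3\log d/\log\log d$ rounds and returns a unit vector $\hat x$. Then $|F(\hat x)|>1/d$ with high probability.*

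From an approximate zero, $O(\log\log d)$ Newton steps bring the residual below $1/d$. The bound therefore applies to approximate zeros, with $\delta/4$ in place of $\delta/3$. Its budget cannot be raised to $d$ in general, since $d$ evaluations in one round reveal an entire quadratic system.

## 3 A heuristic derivation and the explicit algorithm

### 3.1 A heuristic derivation

This subsection is motivation only.

**Step 1: Fresh randomness.** Take a step of squared length $\tau$, orthogonal to all earlier steps. The residual gains fresh noise of size $\tau$ per entry, and the Jacobian gains fresh noise of size $\sqrt\tau$.

**Step 2: Contraction.** The $j$th singular value of the Jacobian is about $j/\sqrt n$. A step with $\lambda=\kappa^2/n$ removes all but $\kappa$ coordinates of the residual. The noise in the next Jacobian makes a fraction $\tau\kappa/\lambda$ of the remainder removable. Taking $\kappa\asymp\tau n$ lets $\tau$ decrease geometrically.

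**Step 3: Recovering the used directions.** Each step forbids a direction, so the descent stalls when $\kappa\approx\log d$. However, a direction used long ago is no longer near the kernel of the Jacobian. Very small moves along it suffice, and their nonlinear effect is negligible. We therefore run a second descent that forbids only $O(\log\log d)$ directions. It sets aside $O(\log\log d)$ equations, which hold by chance in one of several parallel runs.

### 3.2 Explicit form of the algorithm

**Parameters.** Let $\varepsilon>0$ be a small constant, fixed in Section 5.1. Let $\Lambda$ be a power of $\log d$ so large that every $L$ below is at most $\Lambda^{1/10}$. Set
$$\tau_t=\varepsilon(1-\varepsilon)^t,\quad a_t=\sqrt{\tau_t},\quad V_t=\sum_{j=0}^t\tau_j,\quad \Omega_t=\operatorname{diag}\big(p_i(p_i-1)V_t^{p_i-2}\big)^{-1/2}.$$
Let $T$ be the first index with $\tau_T\le\Lambda/n$, and write $a=a_T$ and $\Omega=\Omega_T$. Thus $T\asymp\log d$ and $a^2n\asymp\Lambda$. Let $T'$ be the first index with $\tau_{T'}\le\Lambda^{-6}a^2$.

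An index $1\le j\le T$ is *old* if $a_j\ge\Lambda^7a$, and *recent* otherwise. Let $T_{\rm rec}$ count the recent indices. Choose an even integer $K=O(\log\Lambda)$ with $K\ge20(T'-T+T_{\rm rec}+\log\Lambda)$, and put
$$\lambda_t=\max\{\varepsilon^{-3/2}\tau_t^2n,\ \varepsilon^{-3/4}\tau_tK\}.$$

**A move at time $t$.** The input is $(r,g,J)$, with $J$ defined on a subspace $H$. Compute $w$ from (2) with $(\lambda_t,\tau_t)$, replacing it by zero if $|w|^2>\tau_t/4$. Choose a unit vector $k\in H\cap w^\perp$ minimizing $|Jk|$, with sign such that $\langle r+g+Jw,Jk\rangle\le0$. Return the step $u=w+\alpha k$, with $\alpha>0$ chosen so that $|u|^2=\tau_{t+1}$, and the subspace $H\cap\{w,k\}^\perp$. Note that $\alpha^2\ge\tau_{t+1}/2$.

**Stage 0: Perturbation.** There are $M=\lceil\exp(C(\log\log d)^2)\rceil$ parallel runs. For run $\ell$, draw a uniform unit vector $o_\ell$ and $\xi_\ell\sim\mathsf N(0,\frac12\tau_{T+1}^2I_n)$. Define
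$$G_i(x)=\sum_{\ell=1}^M(\Omega^{-1}\xi_\ell)_i\,\big(\langle x,o_\ell\rangle/a_0\big)^{p_i},\qquad F'=F-G.$$
We describe one run and drop the index $\ell$. It works with $f(y)=F'(a_0o+y)$ for $y\in o^\perp\cong\mathbb R^n$.

**Stage 1: First descent.** Write $f(0)=\sum_{t=0}^T\zeta_t$ by sampling from the following Gaussian model, conditionally on the sum. All entries are independent, $\operatorname{Var}\zeta_{t,i}=\tau_0^{p_i}\tau_t^2$ for $t\ge1$, and $\zeta_0$ carries the rest of the variance $\tau_0^{p_i}$.

Start from $y_0=r_0=0$ and $H_0=\mathbb R^n$. For $t=0,\dots,T$, put $g_t=f(y_t)-\sum_{j>t}\zeta_j-r_t$. Apply a move to $(\Omega_tr_t,\Omega_tg_t,\Omega_tDf(y_t)|_{H_t})$, obtaining $u_{t+1}$, $k_{t+1}$ and $H_{t+1}$. Set
$$y_{t+1}=y_t+u_{t+1},\qquad r_{t+1}=r_t+g_t+Df(y_t)u_{t+1}.$$

**Stage 2: Second descent.** Put $y=y_T$, $e_j=u_j/a_j$ and $S=\operatorname{span}(e_1,\dots,e_T)$. Write $\bar f=\Omega f$ and $J=D\bar f(y)$. For $v,v'\in S^\perp$, define
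$$Q(v,v')=\tfrac12D^2\bar f(y)[v,v'],\qquad \mathsf m(v)=\bar f(y)+Jv+Q(v,v)+\xi .$$
Choose two subspaces:

- $U$ has dimension $K$, is orthogonal to $\Omega r_{T+1}$ and to every old $Je_j$, and lies in the span of the $T+K+1$ lowest left singular vectors of $J|_{S^\perp}$.
- $Z\subset S^\perp$ has dimension $K/2$, is orthogonal to $u_{T+1}$, and lies in the span of the $K$ lowest right singular vectors of $J|_{S^\perp}$.

Let $E$ be the orthogonal complement of $U$ and the old $Je_j$, and let $H_*=S^\perp\cap Z^\perp$. Start from
$$v_{T+1}=u_{T+1},\qquad r'_{T+1}=\Pi_E\Omega r_{T+1},\qquad H'_{T+1}=H_*\cap u_{T+1}^\perp .$$
For $T<t<T'$, put $g'_t=\Pi_E\mathsf m(v_t)-r'_t$ and apply a move to $(r'_t,g'_t,\Pi_ED\mathsf m(v_t)|_{H'_t})$. Update $v_t$, $r'_t$ and $H'_t$ as in Stage 1. Each move needs $Q(v_t,\cdot)$, which interpolation recovers from $P$ simultaneous evaluations on a line.

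Let $\hat u_t=v_t+\sum_{j\text{ old}}z_je_j$, where $\sum z_jJe_j$ cancels the component of $\mathsf m(v_t)$ in the span of the old $Je_j$. Write $v_*=v_{T'}$ and $u_*=\hat u_{T'}$.

**Stage 3: Newton steps.** Apply $\lceil\log_2d\rceil$ Newton steps to $F$ on the hyperplane $a_0o+o^\perp$, starting at $a_0o+y+u_*$. Normalize the result. Return the result of any run that satisfies (3).

The counts in Theorem 2 follow by inspection. It remains to prove correctness.

## 4 Proof of Theorem 1: The one-step prediction

By conditioning on part of $\Xi$, we may take $\Xi=\sqrt{\tau/P}\,W$ with $W$ standard Gaussian. Rotate the rows so that $r$ is a multiple of the first coordinate vector. Let $j_1$ be the first row of $J$ and $J_{-1}$ the remaining rows. The leave-one-out identity is
$$r^\top Rr=\frac{|r|^2}{1+j_1^\top(J_{-1}^\top J_{-1}+\lambda I)^{-1}j_1}.$$
Since $\mathsf N_\lambda(J_{-1})\ge\mathsf N_\lambda(J)\ge\kappa/A$, fact (G4) bounds the quadratic form below by $\gamma/(2AP)$, except with probability $e^{-\kappa/16A}$. Hence, for $\gamma\le1$,
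$$\Delta:=r^\top(I-R)r\ge c_1\gamma|r|^2,\qquad c_1=1/(4AP).$$
Also by (G4), $g^\top Rg\le5A\kappa\tau^2=5A\gamma\lambda\tau$, except with probability $e^{-A\kappa}$. If $\gamma\le1/(80A)$, then
$$|w|\le\theta\sqrt{\Delta/\lambda}+\sqrt{g^\top Rg/\lambda}\le\sqrt\tau/2 .$$

Next, $r+g+Jw=\tilde r+Rg$ with $\tilde r=r-\theta(I-R)r$. If $\gamma\le1/(16c_1\Theta)$, then
$$|\tilde r|^2\le|r|^2-\theta\Delta=|r|^2-\min\{\Delta,\lambda\tau/16\}\le(1-c_1\gamma)\Theta\lambda\tau .$$
Given $J$, the cross term $2\langle\tilde r,Rg\rangle$ is centered Gaussian with variance at most $4\Theta\lambda\tau^3$. It exceeds $\sqrt\Theta\,\gamma\lambda\tau$ with probability at most $e^{-\gamma\kappa/8}$. Therefore
$$|r+g+Jw|^2\le(1-c_1\gamma)\Theta\lambda\tau+(5A+\sqrt\Theta)\gamma\lambda\tau .$$
Choose $\Theta$ with $5A+\sqrt\Theta\le c_1\Theta/2$, and then choose $\gamma_*$ and $c_*$ small enough. ∎

## 5 Proof of Theorem 2: Convergence guarantees

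The Cameron–Martin norm of $G$ for the model (1) is at most $C\sum_\ell|\xi_\ell|$, whose mean is $d^{-1/2+o(1)}$. At a cost $o(1)$ in total variation, we may thus assume that $F'$ follows (1) and is independent of all $(o_\ell,\xi_\ell)$.

### 5.1 The first descent

**Revealing the system.** Given a subspace, sort the monomials by their degree in the variables orthogonal to it. By orthogonal invariance, the groups of degree $0$, degree $1$ and degree at least $2$ are independent. Evaluations in the subspace involve only the first two groups. If we enlarge the subspace using this information, the third group is still fresh and can be split in the same way. We extend each newly revealed linear form to the whole space with auxiliary independent Gaussians.

Applying this to $e_1,\dots,e_T$ gives, for $v\perp S$,
$$f\Big(\sum_jz_je_j+v\Big)=\sum_\beta z^\beta b_\beta+\sum_\alpha z^\alpha W_\alpha v+\sum_{k\ge2}\sum_\nu z^\nu\,\mathcal T_{\nu,k}[v,\dots,v].\tag{4}$$
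There are at most $L$ terms. Write $\operatorname{top}(\beta)$ for the largest index in $\beta$, with $\operatorname{top}(0)=0$. If $t=\operatorname{top}(\beta)$ and $\beta_t=1$, then $b_\beta=W_{\beta-\mathbf 1_t}e_t$. The remaining $b_\beta$, the $n\times n$ matrices $W_\alpha$ and the tensors are independent centered Gaussians with bounded variances.

Let $\mathcal F_t$ be generated by $\zeta_0,\dots,\zeta_t$ and the $W_\alpha$ and $b_\beta$ with top index at most $t$, excluding $b_0$. The move at time $t$ is $\mathcal F_t$-measurable. Put
$$B_t=\sum_{\operatorname{top}(\alpha)\le t}\Big(\prod_ja_j^{\alpha_j}\Big)W_\alpha .$$
Then $Df(y_t)=B_t$ on $\{e_1,\dots,e_t\}^\perp$. The matrices $B_t$ have independent increments, and row $i$ has independent entries of variance $p_iV_t^{p_i-1}$. In particular, $\Omega_t(B_t-B_{t-1})$ has variances at least $\tau_t/P$.

The vector $g_t$ is Gaussian and independent of $\mathcal F_{t-1}$ and all $W_\alpha$. For $t\ge1$, its variance in a row of degree $p$ is
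$$V_t^p-V_{t-1}^p-pV_{t-1}^{p-1}\tau_t+\tau_0^p\tau_t^2\le p(p-1)V_t^{p-2}\tau_t^2 .$$
So $\Omega_tg_t$ has covariance at most $\tau_t^2I$. The same holds for $g_0=\zeta_0$.

**Unobserved randomness.** The Stage 1 iterates and $f(y)$ depend on $(b_{2\mathbf 1_j},\zeta_j)$ only through $\tau_jb_{2\mathbf 1_j}+\zeta_j$, whose summands have comparable variances. The monomial $z_j^2$ affects $J$ only in direction $e_j$. Gaussian regression therefore gives
$$Je_j=(\text{a term independent of }\chi_1,\dots,\chi_T)+c\,a_j\chi_j.\tag{5}$$
Here the $\chi_j$ are independent standard Gaussian vectors. They are independent of the Stage 1 iterates, the $W_\alpha$ and the tensors.

**Lemma 1.** *Whp, for all $t\le T$, the matrix $B_t$ is regular from $\log d$, and*
$$|\Omega_tr_{t+1}|^2\le\Theta\lambda_{t+1}\tau_{t+1},\qquad |B_tk_{t+1}|\le L/\sqrt n .$$

*Proof.* Regularity follows from (G1), and the bound on $k_{t+1}$ from interlacing. The matrix $\Omega_tB_t$ has row variances $V_t/(p_i-1)$, and $H_t$ has codimension at most $2t$. So the event in Theorem 1 holds with $\kappa=\min\{n,\sqrt{\lambda_tn/V_t}\}\ge c\Lambda$, for an $A$ that does not depend on $\varepsilon$. The corresponding gain is
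$$\gamma=\min\{\varepsilon^{3/2}/\tau_t,\ \varepsilon^{3/4}/\sqrt{V_t}\}\in[\varepsilon^{3/4},\varepsilon^{1/4}].$$
Fix $A$ large enough for this proof and that of Lemma 5. Then fix $\varepsilon$ with $\varepsilon^{1/4}\le\gamma_*$ and $c_*\varepsilon^{3/4}\ge4\varepsilon$.

Suppose that $|\Omega_tr_t|^2\le\Theta\lambda_t\tau_t$. Theorem 1 and the sign of $k_{t+1}$ give
$$|\Omega_tr_{t+1}|^2\le(1-4\varepsilon)\Theta\lambda_t\tau_t+L\tau_t/n\le(1-3\varepsilon)\Theta\lambda_t\tau_t\le\Theta\lambda_{t+1}\tau_{t+1},$$
since $\lambda_t\ge c\Lambda^2/n$. As $\Omega_{t+1}\preceq\Omega_t$, the induction continues. ∎

### 5.2 Local geometry

For a matrix $B$ and a scale $\rho\in(0,1]$, put $\eta=\rho^2\sqrt n$ and
$$|v|_{B,\rho}^2=v^\top(I+\eta^{-2}B^\top B)^{1/2}v,\qquad \|b\|_{B,\rho}^2=n^{-1/2}\,b^\top(BB^\top+\eta^2I)^{-1/2}b .$$
Let $Y$ be spanned by the left singular vectors with singular value at most $\eta$. The singular value decomposition gives the following facts.

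- **(N1)** $|v|\le|v|_{B,\rho}$ and $\|b\|_{B,\rho}\le|b|/(\rho\sqrt n)$.
- **(N2)** $\|Bv\|_{B,\rho}\le\rho|v|_{B,\rho}\le\|Bv\|_{B,\rho}+\rho|v|$.
- **(N3)** The vector $w=B^\top(BB^\top+\eta^2I)^{-1}b$ satisfies $\rho|w|_{B,\rho}\le\|b\|_{B,\rho}$ and $|b-Bw|\le\rho\sqrt n\,\|b\|_{B,\rho}$.
- **(N4)** $|\Pi_Yb|\le2\rho\sqrt n\,\|b\|_{B,\rho}$ and $|\Pi_YBv|\le\eta|v|$. If $B$ is regular from $c\rho^2n$, then $\dim Y\asymp\rho^2n$.

The next two lemmas are proved in Appendix B.

**Lemma 2.** *Let $B$ be fixed and regular from $c\rho^2n$. Let $\mathcal T$ be an $\mathbb R^n$-valued $k$-linear map, $0\le k\le P$, whose entries are independent centered Gaussians of variance at most $C$. With probability at least $1-e^{-\rho^2n}$, for all $v_1,\dots,v_k$,*
$$\|\mathcal T[v_1,\dots,v_k]\|_{B,\rho}\le C\sqrt{\log d}\,\prod_i|v_i|_{B,\rho}.$$

The tensors in (4) are symmetrizations of such maps, so they obey the same bound.

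**Lemma 3.** *Let $B$ be a fixed $n\times n$ matrix with $|B|\le C\sqrt n$. Let $B'=B+\Xi$, where $\Xi$ has independent rows $\mathsf N(0,s_i^2I)$ and $s_i\asymp\rho'\le1$. If $\rho^2n\ge c\Lambda$, then for every fixed $b$,*
$$\mathbb E\big[\|b\|^2_{B',\rho}\,\mathbf 1\{B'\text{ is regular from }\log d\}\big]\le C\log d\,\|b\|^2_{B,\rho'}.$$
*The same holds with both matrices transposed.*

For the rest of Section 5, set $B=\Omega B_T$ and $h=\Lambda a$. Abbreviate the two norms at $(B,h)$ to $|\cdot|_h$ and $\|\cdot\|$. For $u=v+\sum_jz_je_j$ with $v\perp S$, define
$$[\![u]\!]=|v|_h+\sum_j(1+a_j/h)|z_j| .$$
Let $u^\circ$ be $u$ with its old coordinates removed. Old coordinates satisfy $|z_j|\le\Lambda^{-6}[\![u]\!]$.

**Lemma 4.** *The following hold whp.*

*(a) $\|\bar f(y)\|\le La^2$ and $\|Je_j\|\le La_j$. Every Taylor coefficient of $\bar f$ at $y$, in the variables $(z,v)$, has norm at most $L$ from $|\cdot|_h$ to $\|\cdot\|$.*

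*(b) $h[\![u]\!]\le L(\|Ju\|+h|u^\circ|)$ for all $u$.*

*(c) For every $b$ there is $v\perp S$ with $h|v|_h\le L\|b\|$ and $|b-Jv|\le Lh\sqrt n\,\|b\|$.*

The proof is in Appendix A.1.

### 5.3 The second descent

Given $\mathcal F_T$, the rows of $2Q$ are independent GOE forms on $S^\perp$, with off-diagonal variance one. The moves of Stage 2 use $Q$ only through $\Pi_EQ$ on $H_*\times H_*$. Revealing as before, $g'_t$ is a fresh Gaussian vector with covariance at most $\tau_t^2I$. The Jacobian on $H'_t$ is the restriction of
$$A_t=\Pi_EJ|_{H_*}+\sum_{j=T+1}^ta_jW'_j,$$
with independent standard Gaussian matrices $W'_j$. This matrix has $K/2-T_{\rm rec}$ more columns than rows. By interlacing,
$$|\Pi_UJ|_{S^\perp}|\le L/\sqrt n,\qquad |J|_Z|\le L/\sqrt n.\tag{6}$$
Put $\mathsf m^\circ=\mathsf m-\Pi_U\xi$.

**Lemma 5.** *Whp, each $A_t$ is obtained by deleting rows from a square matrix that is regular from $\log\Lambda$. Moreover,*
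$$\|\Pi_E\mathsf m(v_*)\|\le L\Lambda^{-6}a^2,\qquad |\Pi_U\mathsf m^\circ(v_*)|\le C\sqrt K\,a^2,\qquad [\![u_*]\!]\le La .$$

*Proof.* **Regularity.** Pad $\Pi_EJ|_{H_*}$ with zero rows to form a square matrix $A^\square$. Then $A_t$ is a row submatrix of $A^\square+sW$, where $s\asymp a$ and $W$ is standard Gaussian.

Let $W^0$ be another standard Gaussian matrix. By interlacing and (G1), whp
$$\sigma_j(cW^0)\le\sigma_j(A^\square)\le\sigma_j(CW^0)$$
for all $j$ above some index of order $\log d$. The constants in this display do not depend on $\varepsilon$. Replace the lower singular values of $A^\square$ by those of $cW^0$. This changes $A^\square$ by at most $L/\sqrt n$ in Frobenius norm, and so changes the law of $A^\square+sW$ by at most $L/\sqrt\Lambda$ in total variation.

By (G2), the singular values of the modified sum are stochastically bounded by those of the centered Gaussian matrices $cW^0+sW$ and $CW^0+sW$. Now apply (G1) and a union bound over $t$.

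**Residuals.** The matrix $A_t|_{H'_t}$ has a kernel of dimension at least $K/4$. Together with regularity, this gives the event in Theorem 1 with $\kappa=\max\{\varepsilon^{-3/4}\tau_tn,K\}$ and $\gamma=\varepsilon^{3/4}$. Again $A$ does not depend on $\varepsilon$. The vector $k$ of each move now lies in the kernel.

The induction of Lemma 1 gives $|r'_t|^2\le\Theta\lambda_t\tau_t\le C\Lambda\tau_t^2$, with failure probability $O(Ke^{-cK})$. By (N1) and Lemma 2, $\|\Pi_E\mathsf m(v_t)\|\le L\tau_t$. This proves the first bound.

Since $\bar f(y)+Jv_{T+1}=\Omega r_{T+1}$ is orthogonal to $U$,
$$\Pi_U\mathsf m^\circ(v_t)=\Pi_UJ(v_t-v_{T+1})+\Pi_UQ(v_t,v_t).$$
Here $|v_t|\asymp a$, and $\Pi_UQ$ is independent of the moves. So (6) and (G4) give the second bound for all $t$.

**Size of the correction.** By construction,
$$J\hat u_t=\Pi_E\mathsf m(v_t)+\Pi_U\mathsf m^\circ(v_t)-\bar f(y)-(\xi-\Pi_U\xi)-Q(v_t,v_t).$$
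The first four terms have $\|\cdot\|$-norm at most $La^2$. Put $v_T=0$ and expand the last term around $v_{t-1}$. The value of $Q$ at the new increment is a fresh Gaussian vector, of norm at most $La^2$. Lemma 4(a,b) therefore gives, for a fixed polylogarithmic $L_1$,
$$h|v_t|_h\le h[\![\hat u_t]\!]\le L_1\big(ha+|v_{t-1}|_h^2+|v_{t-1}|_h|v_t|_h\big).$$
Since $L_1^2a\ll h$, induction yields $[\![\hat u_t]\!]\le3L_1a$. ∎

For $u=v+\sum z_je_j$, define the model Jacobian
$$J_*u=Ju+2Q(v_*,v)+\sum_{j\text{ recent}}z_jD^2\bar f(y)[e_j,v_*].$$

**Lemma 6.** *Whp, $J_*$ is invertible and $[\![J_*^{-1}b]\!]\le L\Lambda^2a^{-1}\|b\|$ for all $b$.*

The proof is in Appendix A.2.

### 5.4 Putting the pieces together

Call a run *good* if the conclusions of Lemmas 1 and 4–6 hold. This event has probability $1-o(1)$ and does not depend on $\Pi_U\xi$. Call the run *lucky* if $|\Pi_U\mathsf m(v_*)|\le\Lambda^{-6}a^2$.

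Condition on everything except the $K$-dimensional Gaussian vector $\Pi_U\xi$. By Lemma 5, a good run is lucky with probability at least
$$\pi=e^{-CK}\big(c\Lambda^{-6}/\sqrt K\big)^K\ge e^{-C(\log\log d)^2}.$$
Given $F'$, the runs are independent and identically distributed. Whp, their conditional probability of being good is at least $1/2$. Taking $M\ge\pi^{-1}\log d$, some run is good and lucky whp.

In run $\ell$, the true normalized system is
$$\Phi(u)=\Omega F(a_0o_\ell+y+u)=\bar f(y+u)+\xi_\ell+\widetilde G(u),$$
where $\widetilde G$ collects the perturbations of the other runs. The point $a_0o_\ell+y$ is independent of every other $o_{\ell'}$. Whp, all these inner products are at most $d^{-1/2}\log d$ in absolute value, and all $|\xi_{\ell'}|\le Ca^2\sqrt n$. On the ball $[\![u]\!]\le h$, the Euclidean norms of $\widetilde G$, $D\widetilde G$ and $D^2\widetilde G$ are then at most
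$$a^2d^{-1/2+o(1)},\qquad a^2d^{o(1)},\qquad d^{-1/2+o(1)}.$$
By (N1), these terms are negligible below.

Consider a good and lucky run. Every Taylor term omitted from the model at $u_*$ either has degree at least three, or is quadratic and contains an old coordinate. The same is true of the terms omitted from $J_*$. Lemmas 4(a) and 5 give
$$\|\Phi(u_*)\|\le L\Lambda^{-6}a^2,\qquad \|(D\Phi(u_*)-J_*)u\|\le L\Lambda^{-6}a\,[\![u]\!].$$
Also, $D\Phi$ is $L$-Lipschitz on the ball. By Lemma 6, $D\Phi(u_*)^{-1}$ has norm at most $\mu=L\Lambda^2/a$. Thus
$$\mu^2L\,\|\Phi(u_*)\|\le L\Lambda^{-2}\le1/4,\qquad \mu\|\Phi(u_*)\|\ll h .$$
The Newton–Kantorovich theorem now applies. After $k$ steps, the iterate is within $2^{2-2^k}\mu\|\Phi(u_*)\|$ of a zero, at which the inverse Jacobian has norm at most $2\mu$.

By (N1), the Euclidean norm of that inverse is at most $2\mu/(h\sqrt n)\le L\sqrt n$. At a zero $x$ we have $DF(x)x=0$, so passing from $o^\perp$ to $x^\perp$ cannot decrease the least singular value. Normalizing $x$ changes it by a bounded factor. With $k=\lceil\log_2d\rceil$, we obtain (3). ∎

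## 6 Proof of Theorem 3: The lower bound

Fix the algorithm's randomness and count its output as a final query. Let $q$ be the resulting number of rounds, and let $S_j$ be the span of the points queried in the first $j$ rounds. By adding queries, we may assume $\dim S_j=j\lceil d^{1-\delta}\rceil$. Choose an adapted orthonormal basis, and put $\rho_0=d^{-\delta/4}$ and $L_0=C\sqrt{\log d}$.

**Claim.** *Whp, for all $j\le q$, $x\in S_j$ and $v\perp S_j$ with $|x+v|=1$ and $|F(x+v)|\le1/d$,*
$$\Delta:=\operatorname{dist}(x,S_{j-1})\le CL_0\max\{|v|,\rho_0\}.$$

Suppose that $|F(\hat x)|\le1/d$, and let $t_j=\operatorname{dist}(\hat x,S_j)$. The claim gives $t_{j-1}\le CL_0\max\{t_j,\rho_0\}$. Since $t_0=1$ and $t_q=0$, we get $1\le(CL_0)^q\rho_0$. This forces $q\ge(\delta/2-o(1))\log d/\log\log d$, a contradiction. It remains to prove the claim.

**Step 1: Reduction to fixed coordinates.** Put $t=\max\{|v|,\rho_0\}$. We may assume $t\le c/L_0$, so that $|x|\ge1/2$. Round the coordinates of $x$ to a net of mesh $d^{-P-3}$. Whp this keeps $|F(x+v)|\le2/d$. The net has $\exp(O(d^{1-\delta}\log^2d))$ points. It therefore suffices to treat fixed coordinates, uniformly in $v$, with failure probability $e^{-c\rho_0^2n}$.

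Reveal $F$ round by round, as in Section 5.1. Then
$$F(x+v)=\phi+Bv+\mathcal H(v).$$
Here $B$ is a Gaussian matrix with row variances of order one, and its one extra column does not affect Section 5.2. The map $\mathcal H$ is a sum of Gaussian forms of degrees $2,\dots,P$, independent of $(\phi,B)$. We extend it to $\mathbb R^d$ with auxiliary Gaussians.

The part of $\phi$ of degree at least two in $S_j\cap S_{j-1}^\perp$ has covariance at least $c\Delta^4I$. It is independent of $B$ and of the rest of $\phi$. Let $Y_\rho$ be the space in (N4). By (G1) and (G4), for all dyadic $\rho\in[\rho_0,1]$,
$$|\Pi_{Y_\rho}\phi|\ge c\,\Delta^2\rho\sqrt n.\tag{7}$$

**Step 2: Bounding the nonlinear term.** Put $\mu_\rho=\|\mathcal H(v)\|_{B,\rho}$ and $v_\rho=-B^+(I-\Pi_{Y_\rho})\phi$, where $B^+$ is the pseudoinverse. On the singular directions below $\eta$, the vector $v-v_\rho$ agrees with $v$. On the others, $B(v-v_\rho)=F(x+v)-\mathcal H(v)$. Hence
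$$|v_\rho|+|v-v_\rho|_{B,\rho}\le C(t+\mu_\rho/\rho).$$
The vector $v_\rho$ is independent of $\mathcal H$. Expand $\mathcal H$ around $v_\rho$, and apply Lemma 2 to each tensor with some arguments fixed at $v_\rho/|v_\rho|$. This gives
$$\mu_\rho\le L_0(t+\mu_\rho/\rho)^2\qquad\text{whenever }t+\mu_\rho/\rho\le c.\tag{8}$$
At $\rho=1$, Lemma 2 gives $\mu_1\le L_0t^2$ directly. Also, $\mu_\rho\le2\mu_{2\rho}$ by the definition of the norm.

Suppose that $\mu_{2\rho}\le4L_0t^2$ and $\rho\ge8L_0t$. Then $\mu_\rho/\rho\le t$, and (8) gives $\mu_\rho\le4L_0t^2$. By induction, this bound holds at a dyadic scale $\rho\asymp L_0t$.

**Step 3: Projection.** At this scale, (7) and (N4) give
$$c\,\Delta^2\rho\sqrt n\le\rho^2\sqrt n\,t+2\rho\sqrt n\,\mu_\rho+2/d .$$
Therefore $\Delta^2\le CL_0t^2$, which proves the claim. ∎

## 7 Discussion

In bounded degree, a real zero can be found in almost linear time. For any evaluation budget between $(\log d)^{C\log\log d}$ and $d^{1-\delta}$, the number of rounds needed is $\log d$ up to a factor $O(\log\log d)$.

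Our results have three limitations. The degree bound is fixed, so they do not cover growing degrees. The guarantees hold with high probability, and we do not decide solvability on the exceptional event. Finally, the total number of evaluations is not determined: it lies between $\log d/\log\log d$ and $(\log d)^{O(\log\log d)}$. The excess in the upper bound comes from the $K$ equations left to chance.

## References

- J. Banks, A. Kulkarni, S. Mukherjee, N. Srivastava. Gaussian regularization of the pseudospectrum and Davies' conjecture. *Comm. Pure Appl. Math.*, 2021.
- C. Beltrán, L. M. Pardo. Smale's 17th problem: Average polynomial time to compute affine and projective solutions. *J. Amer. Math. Soc.*, 2009.
- E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model. *Comm. Math. Phys.*, 2014.
- P. Bürgisser, F. Cucker. On a problem posed by Steve Smale. *Ann. of Math.*, 2011.
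- P. Bürgisser, F. Cucker, P. Lairez. Rigid continuation paths II. *Forum Math. Pi*, 2023.
- N. El Karoui, D. Bean, P. Bickel, C. Lim, B. Yu. On robust regression with high-dimensional predictors. *PNAS*, 2013.
- P. Lairez. A deterministic algorithm to compute approximate roots of polynomial systems in polynomial average time. *Found. Comput. Math.*, 2017.
- P. Lairez. Rigid continuation paths I. *J. Amer. Math. Soc.*, 2020.
- B. Laurent, P. Massart. Adaptive estimation of a quadratic functional by model selection. *Ann. Statist.*, 2000.
- M. Lou, K. A. Verchand, A. Pananjady. Hyperparameter tuning via trajectory predictions: Stochastic prox-linear methods in matrix sensing. arXiv:2402.01599, 2024.
- A. Montanari, E. Subag. On Smale's 17th problem over the reals. arXiv:2405.01735, 2024.
- A. Montanari, E. Subag. Tight Lipschitz hardness for solving random polynomial equations. arXiv:2611.28390, 2026.
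- A. Sankar, D. Spielman, S.-H. Teng. Smoothed analysis of the condition numbers and growth factors of matrices. *SIAM J. Matrix Anal. Appl.*, 2006.
- M. Simchowitz, A. El Alaoui, B. Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. *STOC*, 2018.
- S. Smale. Mathematical problems for the next century. *Math. Intelligencer*, 1998.
- P. Śniady. Random regularization of Brown spectral measure. *J. Funct. Anal.*, 2002.
- E. Subag. Following the ground states of full-RSB spherical spin glasses. *Comm. Pure Appl. Math.*, 2021.
- E. Subag. Geometry of spherical spin glasses. arXiv:2601.15966, 2026.
- S. Szarek. Condition numbers of random matrices. *J. Complexity*, 1991.

## Appendix A: Deferred proofs for the convergence result

We work on the event of Lemma 1. Rescaling rows by factors of order one changes the weighted norms only by constant factors, as the proof of Lemma 3 shows. We use this to pass between $B_T$ and $B=\Omega B_T$.

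### A.1 Proof of Lemma 4

**Part (a).** Lemma 2 bounds the tensors in (4), and those $b_\beta$ that are independent of the $W_\alpha$. It also gives $\|\Omega g_T\|\le La^2$. Together with Lemma 1 and (N1), this bounds $\bar f(y)=\Omega(r_T+g_T)$.

Let $t\ge\operatorname{top}(\alpha)$. Rowwise regression gives $W_\alpha=\Gamma B_t+W'$, where $\Gamma$ is bounded and diagonal and $W'$ is independent of $B_t$. Since $|B_t|\le C\sqrt n$, we have $|B_tv|\le C\rho\sqrt n\,|v|_{B_t,\rho}$. By (N1) and Lemma 2,
$$\|W_\alpha v\|_{B_t,\rho}\le L|v|_{B_t,\rho}\qquad\text{for }\rho\in\{a_{t+1},h\}.\tag{9}$$

It remains to bound the vectors $W_\alpha e_{t+1}$. Use the norms at $(B_t,a_{t+1})$ and the identity
$$B_tu_{t+1}=r_{t+1}-r_t-g_t .$$
Each term on the right has norm at most $L\tau_t$, by Lemmas 1 and 2. Hence $\|B_te_{t+1}\|\le La_{t+1}$. By (N2), $e_{t+1}$ has weighted norm at most $L$, and (9) gives $\|W_\alpha e_{t+1}\|\le L$.

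Both vectors are $\mathcal F_t$-measurable. For $t<T$, the increment $B_T-B_t$ is independent of $\mathcal F_t$, with row standard deviations of order $a_{t+1}$. Lemma 3 and Markov's inequality transfer both bounds to the norm at $(B,h)$. This bounds every Taylor coefficient.

Finally, $Df(y)e_j$ is $B_{j-1}e_j$ plus at most $L$ vectors $b_\beta$. Each of these carries a factor $a_k\le a_j$ for some $k\ge j$. Hence $\|Je_j\|\le La_j$.

**Part (b).** Let $Y$ be the space in (N4) at $(B,h)$. It is independent of the $\chi_j$, and $\dim Y\asymp h^2n\gg T$. By (5) and (G4), each $\Pi_YJe_j$ is at distance at least $ca_jh\sqrt n$ from the span of the others. Since $Jv=Bv$ for $v\perp S$, (N4) gives
$$c\,h\sqrt n\max_ja_j|z_j|\le|\Pi_Y(Ju-Bv)|\le2h\sqrt n\,\|Ju\|+h^2\sqrt n\,|v| .$$
So $\sum_ja_j|z_j|\le L(\|Ju\|+h|v|)$. By (N2) and part (a),
$$h|v|_h\le\|Ju\|+L\sum_ja_j|z_j|+h|v| .$$
To finish, use $h\le a_j$ for old indices and $|z_j|\le|u^\circ|$ for recent ones.

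**Part (c).** Take $w$ from (N3). We correct it so that it becomes orthogonal to $S$. The transposed form of Lemma 3, with (N1), gives $\|e_j\|_{B^\top,h}\le L/(a_j\sqrt n)$. By duality,
$$|\langle w,e_j\rangle|\le L\min\{1,h/a_j\}\,|w|_h.\tag{10}$$

The later moves of Stage 1 never examine the direction $k_j$. So, given $\mathcal F_{j-1}$, the vector $\psi_j=\Omega(B_T-B_{j-1})k_j$ is independent of $(H_T,B|_{H_T})$. It is Gaussian with variances $O(a_j^2)$. With $\eta=h^2\sqrt n$, we therefore have whp
$$\min_{v\in H_T}\big\{|\psi_j+Bv|^2+\eta^2|v|^2\big\}\le La_j^2\,\mathsf N_{\eta^2}\big((B|_{H_T})^\top\big)\le La_j^2h^2n .$$
Let $v^j$ be the minimizer, and put $k'_j=(k_j+v^j)/\langle k_j,e_j\rangle$. The denominator is at least $1/\sqrt2$, and $\langle k'_j,e_i\rangle=\mathbf 1\{i=j\}$. Lemma 1, (N1) and (N2) give
$$|Bk'_j|\le La_jh\sqrt n,\qquad |k'_j|_h\le L(1+a_j/h).$$
By (10), the vector $v=w-\sum_j\langle w,e_j\rangle k'_j$ has the required properties. ∎

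### A.2 Proof of Lemma 6

By Lemmas 4(a) and 5, $\|(J_*-J)u\|\le(L/\Lambda)h[\![u]\!]$. Thus Lemma 4(b) holds for $J_*$, by absorbing the difference. Lemma 4(c) also holds for $J_*$, by applying it repeatedly to the error and summing a geometric series.

We claim that every equation $J_*u=b$ has a solution with
$$|u^\circ|\le L\sqrt n\,|b|.\tag{11}$$
Given the claim, take $v$ from part (c) and solve $J_*u'=b-J_*v$. Part (b) gives $[\![u']\!]\le Lhn\|b\|$. Since $hn\asymp\Lambda^2/a$, the lemma follows.

To prove (11), note that $J_*e_j=Je_j$ for old $j$. These columns span $(E\oplus U)^\perp$. It therefore suffices to solve the rows in $E$ and $U$ using the other coordinates.

**The rows in $E$.** Put $X_1=\Pi_EJ_*|_{H_*}$. This matrix agrees with $A_{T'}$ on $H'_{T'}$, which has codimension at most $K/10$ in $H_*$. By Lemma 5 and interlacing, its $j$th left singular value is at least $cj/\sqrt n$ for $j>K/2$. Let $E_0$ be spanned by the $K/2$ lowest left singular vectors. There is a map $X_1^+$ with
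$$X_1X_1^+=\Pi_{E\ominus E_0},\qquad |X_1^+|_F\le C\sqrt n .$$

Next put $X_2=\Pi_EJ_*|_Z$. Given $X_1$ and the moves, it is the sum of a matrix bounded by (6) and a matrix of independent $\mathsf N(0,|v_*|^2)$ entries. Since $|v_*|\asymp a$, fact (G3) and Markov's inequality give
$$|(\Pi_{E_0}X_2)^{-1}|\le L/a,\qquad |X_1^+X_2|_F\le La\sqrt n .$$
For $b\in E$, set $x=(\Pi_{E_0}X_2)^{-1}\Pi_{E_0}b$ and $\Psi b=X_1^+(b-X_2x)+x$. Then $\Psi:E\to S^\perp$ is a right inverse of $\Pi_EJ_*$, and $|\Psi|_F\le L\sqrt n$.

**The rows in $U$.** Let $X_3$ be the restriction of $\Pi_UJ_*$ to $S^\perp\oplus\operatorname{span}\{e_j:j\text{ recent}\}$. Let $\mathcal K$ be the kernel of $\Pi_EJ_*$ on this space. It has dimension $K$.

Condition on everything except $\Pi_UQ$ and the vectors $\Pi_U\chi_j$ for recent $j$. This fixes the moves, $\Psi$ and $\mathcal K$. By (5), the rows of $X_3$ are independent Gaussians with covariance at least $ca^2I$. On $S^\perp$, their covariance is at most $Ca^2I$ and their mean is bounded by (6). Hence, whp,
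$$|(X_3|_{\mathcal K})^{-1}|\le L/a,\qquad |X_3\Psi|\le La\sqrt n .$$
The vector
$$u^\circ=\Psi\Pi_Eb+(X_3|_{\mathcal K})^{-1}\big(\Pi_Ub-X_3\Psi\Pi_Eb\big)$$
solves both groups of rows. It satisfies (11), because $1/a\le\sqrt n$. ∎

## Appendix B: Auxiliary lemmas

### B.1 Cited facts

Below, $W$ is an $m\times m$ standard Gaussian matrix and $g$ is a standard Gaussian vector.

- **(G1)** (Szarek, 1991.) With probability at least $1-Ce^{-cj_0^2}$, we have $cj/\sqrt m\le\sigma_j(W)\le Cj/\sqrt m$ for all $j\ge j_0$. The upper range of $j$ follows from $|W|\le3\sqrt m$. Rescaling rows by factors of order one preserves these bounds.
- **(G2)** (Śniady, 2002; real case by Banks et al., 2021, Section 2.3.) Suppose that each of $A_1,A_2$ has distinct singular values and $\sigma_j(A_1)\le\sigma_j(A_2)$ for all $j$. For each $s\ge0$, two copies $W_1,W_2$ of $W$ can be coupled so that $\sigma_j(A_1+sW_1)\le\sigma_j(A_2+sW_2)$ for all $j$. In Lemma 5, an arbitrarily small perturbation ensures distinctness.
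- **(G3)** (Sankar, Spielman and Teng, 2006.) For fixed $A$, we have $\mathbb P\{|(A+W)^{-1}|>x\sqrt m\}\le C/x$.
- **(G4)** (Laurent and Massart, 2000, with Anderson's inequality.) Let $0\preceq\Sigma\preceq I$, let $b$ be fixed, and let $x\ge\operatorname{tr}\Sigma$. Then
$$\mathbb P\big\{|\Sigma^{1/2}(b+g)|^2\le\tfrac12\operatorname{tr}\Sigma\big\}\le e^{-\operatorname{tr}\Sigma/16},\qquad \mathbb P\{g^\top\Sigma g>5x\}\le e^{-x}.$$

### B.2 Proof of Lemma 2

Regularity gives $\operatorname{tr}(BB^\top+\eta^2I)^{-1/2}\le C\sqrt n\log d$, and the same holds for $B^\top$. The unit ball of $|\cdot|_{B,\rho}$ therefore has Euclidean radius at most $1$ and Gaussian width at most $C\rho\sqrt{n\log d}$. The dual ball of $\|\cdot\|_{B,\rho}$ has radius at most $1/(\rho\sqrt n)$ and width at most $C\sqrt{\log d}$.

The norm of $\mathcal T$ is the supremum of a Gaussian multilinear form over these balls. The Sudakov–Fernique inequality bounds its mean by a constant times a sum of products, each containing one width and the other radii. Every such product is at most $C\sqrt{\log d}$. The supremum is $C/(\rho\sqrt n)$-Lipschitz in the underlying standard Gaussians, so Gaussian concentration completes the proof. ∎

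### B.3 Proof of Lemma 3

We use the relations
$$(BB^\top+\eta^2I)^{-1/2}\asymp\int_\eta^\infty(BB^\top+s^2I)^{-1}\,ds,$$
$$b^\top(BB^\top+s^2I)^{-1}b=\min_w\big\{s^{-2}|b-Bw|^2+|w|^2\big\}.$$
They show that rescaling the rows of $B$ and $b$ by factors of order one changes $\|b\|_{B,\rho}$ by a bounded factor. For the norms built from $B^\top B$, the same follows from operator monotonicity of the square root. We may thus assume $\Xi=\rho'W$, which also makes the transposed statement identical. By rotation, take $B=\operatorname{diag}(\sigma_i)$.

Simultaneous sign changes of a row and the corresponding column preserve the law of $B'$ and its regularity. Hence $\mathbb E[(B'B'^\top+s^2I)^{-1}\mathbf 1\{\text{regular}\}]$ is diagonal.

Fix $\eta\le s\le C\sqrt n$ and put $s'=s+\rho'^2\sqrt n$. Let $j_i$ be row $i$ of $B'$, and let $\Sigma=(B'^\top_{-i}B'_{-i}+s^2I)^{-1}$. Then
$$(B'B'^\top+s^2I)^{-1}_{ii}=\frac1{s^2(1+j_i^\top\Sigma j_i)}.$$
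On the regular event, $\operatorname{tr}\Sigma\asymp\sqrt n/s$. The row $j_i$ is $\sigma_i$ times the $i$th coordinate vector, plus independent noise. Both bounds in (G4) then give
$$j_i^\top\Sigma j_i\ge c\big(\rho'^2\sqrt n/s+\sigma_i^2\Sigma_{ii}\big).$$
Column $i$ of $B'_{-i}$ is pure noise. Leaving it out and applying (G4) gives
$$1/\Sigma_{ii}\le s^2+C\rho'^2s\sqrt n\le Css' .$$
These bounds fail with probability at most $Ce^{-c\Lambda}$, and the diagonal entry never exceeds $s^{-2}$. Its expectation on the regular event is therefore at most
$$\frac{Cs'}{s(s'^2+\sigma_i^2)}.$$
For $s>C\sqrt n$, this bound is immediate. Its integral over $s\ge\eta$ is at most $C\log d/(\sigma_i+\rho'^2\sqrt n)$, which proves the lemma. ∎
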